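# Approximating Edit Distance within 1 + o(1) in Quantum Time $n^{1/2+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quantum algorithm that approximates the edit distance of two arbitrary strings of length at most $n$ within a factor $1+o(1)$ in time $n^{1/2+o(1)}$. The exponent is optimal: any multiplicative approximation needs $\Omega(\sqrt n)$ quantum queries. The best previous time for any constant factor, quantum or classical, was $n^{1+o(1)}$.

## 1. Introduction

The edit distance $\mathrm{ed}(x,y)$ is the least number of insertions, deletions and substitutions that turn $x$ into $y$. We are given the lengths $|x|,|y|\le n$ and quantum oracle access to the symbols, which have $O(\log n)$ bits. Time counts oracle calls and elementary gates.

### Previous results

Boroujeni, Ehsani, Ghodsi, HajiAghayi and Seddighin [1] gave a quantum $(7+\varepsilon)$-approximation in time $O(n^{1.858})$ and a larger constant factor in time $O(n^{1.781})$. Their closing section reports improvements to factor $3+\varepsilon$ and to exponents $1.810$ and $1.708$. Classical algorithms have since overtaken these bounds. In the table, $k=\mathrm{ed}(x,y)$.

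| Reference | Model | Factor | Time |
|---|---|---|---|
| Chakraborty et al. [2] | classical | $O(1)$ | $\tilde O(n^{12/7})$ |
| Goldenberg, Rubinstein, Saha [3] | classical | $3+o(1)$ | $n^{1.6+o(1)}$ |
| Andoni, Nosatzki [4] | classical | $O_\varepsilon(1)$ | $n^{1+\varepsilon}$ |
| Mao, Rubinstein [5] | classical | $1+\varepsilon$ | $n^2/2^{\log^{\Omega(1)}n}$ |
| OpenAI [6] | classical | $1+\varepsilon$ | $n^{1+o(1)}$ |
| Gibney et al. [7] | quantum | exact | $\tilde O(\sqrt{n+nk}+k^2)$ |
| Kociumaka, Nogler, Wellnitz [8] | quantum | $n^{o(1)}$ (gap version) | $n^{1/2+o(1)}$ |
| **This paper** | quantum | $1+o(1)$ | $n^{1/2+o(1)}$ |

Sublinear quantum approximations are also known for strings without repeated symbols [9] and for smoothed inputs [10]. We know of no earlier constant-factor approximation that uses $o(n)$ queries on all inputs.

### Our result

**Theorem 1.** There is a quantum algorithm that, with probability at least $2/3$, outputs a number $\hat k$ with
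$$\mathrm{ed}(x,y)\le \hat k\le\Big(1+O\big((\log\log n)^{-2}\big)\Big)\,\mathrm{ed}(x,y).$$
Its worst-case time is
$$\sqrt n\cdot 2^{O(\log n\,\log\log\log n/\log\log n)}=n^{1/2+o(1)}.$$
It uses no quantum random-access memory other than the input oracle.

In particular, every fixed $\varepsilon>0$ admits a $(1+\varepsilon)$-approximation in time $n^{1/2+o(1)}$.

Any multiplicative approximation decides whether a binary string equals $0^n$. This takes $\Omega(\sqrt n)$ quantum queries [11] and $\Omega(n)$ classical queries. So the quantum complexity is $n^{1/2+o(1)}$ for every constant factor greater than one. The result is asymptotic, and the output is the distance rather than an edit script.

### Approach and credit

We compute a coarse table of distances between substrings and refine it repeatedly. This architecture is that of the classical scheme [6]. The following ingredients also appear there:

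- connection costs;
- averaged preliminary tables;
- a comparison tree with a telescoping variance, building on [5];
- online prediction across passes;
- amplification by medians.

Our coarse table is a variant of the shift tree and precision sampling of Andoni, Krauthgamer and Onak [12], using Andoni's device of exponential thresholds [13]. We prove everything we need from these works.

The computation runs on a $b$-ary tree in a small number of passes. Calls to earlier passes are affordable. The exponent is determined by how many calls an entry makes to its children *in the current pass*. A classical algorithm can afford about $b$ such calls. We can afford only about $\sqrt b$, and we cannot share work between branches of a quantum search. The new ingredients are these.

1. **Slope hints.** Each entry receives an approximate slope from its parent. A rigidity lemma then leaves about $b$ candidate alignments, each of which can be scored from a few samples. We search these quantumly.
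2. **List prediction.** Two short lists, learned from earlier passes, remove the error of this search. Their regret bound controls positive parts. As a result the analysis follows only three entries per node, and the tables need not be Lipschitz.
3. **Estimated decrements.** A listed alignment is scored by estimating its decrease since the previous pass, with about $\sqrt b$ calls.
4. **Cheap error control.** Since $b<\log n$, we cannot pay for a union bound over all entries at every level. We average independent copies and track a high moment instead.

## 2. Setup

Logarithms are binary, $n$ is sufficiently large, and $z_+=\max(z,0)$. Let $\lambda=\lceil\log n\rceil$. Let $b$ be the largest power of two at most $\lambda^{1/100}$, and let $L$ be the least power of two at least $(\log\lambda)^2$. Put
$$H=\lceil\log_b n\rceil,\quad T=\lceil H/L^2\rceil,\quad J=b^7,\quad \delta=L^{-4},\quad\gamma=2^{-4L}.$$
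We freely use $H=\Theta(\lambda/\log\lambda)$, $J\le T$, $L=b^{o(1)}$ and $\lambda=2^{o(L)}$.

### 2.1 Distances

Append a common suffix to both strings so that $|x|=b^H$. This preserves their distance. A *diagonal* is an integer in $[-2b^H,2b^H]$. Let $\mu(i,d)=0$ if $1\le i+d\le|y|$ and $x_i=y_{i+d}$, and let $\mu(i,d)=1$ otherwise.

Consider the graph on pairs $(i,d)$, where $0\le i\le|x|$ and $d$ is a diagonal. Its edges are:

- $(i,d)\to(i,d\pm1)$ and $(i,d)\to(i+1,d-1)$, of cost $1$;
- $(i,d)\to(i+1,d)$, of cost $\mu(i+1,d)$.

The distance from $(0,0)$ to $(|x|,|y|-|x|)$ is $\mathrm{ed}(x,y)$. Indeed, the graph contains the usual alignment graph. For the converse, extend $y$ by fresh symbols. Give $(i,d)$ the potential $\mathrm{ed}(x[1..i],y[1..i+d])$ if $i+d\ge0$, and $-d$ otherwise. No edge increases this potential by more than its cost.

Split $[0,|x|]$ into a complete $b$-ary tree of intervals, with leaves of length one at height zero. The children of $v$ are $v_1,\dots,v_b$. A *state* is a pair $s=(p,q)$ of diagonals, and $\|\cdot\|$ is the $\ell_1$ norm. For $v=[l,r]$, let $D(v,s)$ be the distance from $(l,p)$ to $(r,q)$. Then
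$$D(v,s)\ge|q-p|,\qquad |D(v,s)-D(v,s')|\le\|s-s'\|.\tag{1}$$

A *route* at $v$ is a sequence $a=(s_1,\dots,s_b)$ of states $s_i=(p_i,q_i)$. For a table $X$ indexed by nodes and states, put
$$\mathrm{link}(s,a)=|p-p_1|+\sum_{i<b}|q_i-p_{i+1}|+|q_b-q|,\qquad X[s,a]=\mathrm{link}(s,a)+\sum_iX(v_i,s_i).$$
A *chain* $(d_0,\dots,d_b)$ is the route with $s_i=(d_{i-1},d_i)$. Concatenating and cutting paths gives
$$D(v,s)\le D[s,a],\quad\text{with equality for some chain from $p$ to $q$.}\tag{2}$$
If $X\ge D$, then (1) shows that every coordinate of $a$ is within $X[s,a]$ of $p$.

At the leaf $[i-1,i]$, the value of $D$ is $p-q$ if $q<p$, and $q-p+\min_{p\le d\le q}\mu(i,d)$ otherwise. At leaves, let $Z=D$ if $q-p\le1/\gamma$, and $Z=q-p+1$ otherwise. Then $D\le Z\le(1+\gamma)D$, and $Z$ is computable in time $2^{O(L)}$.

For $\theta>0$, let $\Gamma(\theta)$ be the set of diagonals divisible by $\lceil\theta\rceil$. Rounding a diagonal toward zero to $\Gamma(\theta)$ moves it by less than $\theta$.

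### 2.2 Tables and their cost

All classical random choices, called *coins*, are made at the start. Given the input and the coins, each table below is a fixed function. Tables are never stored. The *cost* of a table at height $h$ is the size of a circuit that takes the index of any entry at that height and returns its value with probability at least $0.9$.

We use two standard facts.

- The minimum of $m$ values can be found with bounded error using $O(\sqrt m)$ evaluations [14]. This includes Grover search.
- A bounded-error circuit for a function can be called in superposition by repeating it, copying the majority answer and uncomputing [11]. For any constant $c$, $O(L)$ repetitions give error $2^{-cL}$ in norm per call. Errors add over calls.

Each procedure below makes $2^{O(L)}$ direct calls, so $O(L)$ repetitions of each call and each search suffice.

There are $L^{O(H)}$ coins in total. Coins and local data are accessed by linear scans. The work of each procedure outside its calls is at most a fixed $\Lambda=L^{O(H)}$. This covers enumerating $2^{O(bL)}$ routes, because $bL=o(H)$.

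*Precision.* We describe coins as uniform or mean-one exponential reals. With probability $1-o(1)$ all exponentials lie in $[1/n,n]$, and they are used only after rounding. The estimators of Section 4 round their outputs to $O(\lambda)$ significant bits. Hence all table values are dyadic rationals of $\lambda^{O(1)}$ bits. Uniform coins are only compared with rationals of $\lambda^{O(1)}$ bits. With probability $1-o(1)$, their first $\lambda^{O(1)}$ bits decide all such comparisons. Finite precision therefore adds $o(1)$ to the failure probability.

### 2.3 Reduction to two propositions

Let $\beta=L^{c_0}\sqrt b$, for a sufficiently large absolute constant $c_0$. A table has *price* $C$ if its cost at every height $h$ is at most $C\beta^h$. A table $X$ is *$F$-accurate* if $D\le X\le FD$ at all nodes and states.

**Proposition 2.** There is a table of price $L^{O(H)}$ that is $2^{2L}$-accurate with probability $1-o(1)$.

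**Proposition 3.** There is an absolute constant $c$ with the following property. From an $F$-accurate table of price $C$, where $1\le F\le2^{2L}$, we can construct a table of price $2^{O(LT)}(C+\Lambda)$. It is $(1+cF/L)$-accurate with probability at least $1-1/n$ over fresh coins.

*Proof of Theorem 1.* Start with Proposition 2 and apply Proposition 3 a total of $2L+1$ times. Since $c/L\le1/2$, the factor is at most $3$ after $2L$ applications. It is $1+O(1/L)$ after the last one.

The final price is $2^{O(L^2T)}L^{O(H)}=L^{O(H)}$. Evaluating the root at the state $(0,|y|-|x|)$ therefore costs $b^{H/2}L^{O(H)}$. As $b^H\le bn$, this is the claimed bound. The success probability is $0.9-o(1)$. ∎

## 3. The coarse table

The *pieces* of a node $v$ of height $h\ge1$ are its descendants $\min(h,\lfloor L/\log b\rfloor)$ levels below it. Their number $B$ is at most $2^L$. Recursion into pieces has depth $O(\lambda/L)$.

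At the leaf $[i-1,i]$, put $f(v,d)=\mu(i,d)$. At any other node, for each piece $c$, put
$$m_c(d,\tau)=\min_{|d'-d|\le\tau}f(c,d').$$
Call $\tau\ge0$ *feasible* for $d$ if $\sum_cm_c(d,\tau)\le\tau$. Let $f(v,d)$ be the least feasible value. Feasibility is monotone in $\tau$, and by induction $f$ is integer-valued.

**Lemma 4.** The function $f(v,\cdot)$ is $1$-Lipschitz. At height $h$,
$$f(v,p)\le D(v,(p,q)),\qquad D(v,(p,p))\le(1+2^{L+1}h)f(v,p).$$

*Proof.* All three claims hold at leaves. If $\tau$ is feasible for $d$, then $\tau+|d-d'|$ is feasible for $d'$. This gives the Lipschitz property.

Next, cut a path of cost $k$ starting on diagonal $p$ into subpaths across the pieces. Each subpath starts within $k$ of $p$. By induction, $k$ is feasible for $p$.

Finally, let $\tau=f(v,p)$. In each piece, move from $p$ to a diagonal attaining $m_c(p,\tau)$, cross the piece, and move back. By induction this costs at most $2B\tau+(1+2^{L+1}(h-1))\tau$. ∎

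*Proof of Proposition 2.* We construct a table $\tilde f$ with $f\le\tilde f\le2f$. By Lemma 4 and (1), the table
$$|p-q|+(1+2^{L+1}H)\tilde f(v,p)$$
is then $2^{2L}$-accurate.

Let $\eta=\Theta(\lambda^{-2})$ be a power of two. At leaves, let $\tilde f=f$. Suppose that $f\le\tilde f\le\alpha f$ on the pieces of $v$, where $\alpha\le2$.

A *trial* consists of independent exponentials $\xi_c$, one per piece. Round each up to a positive multiple $\xi'_c$ of $\eta/B$. Given $d$ and $\tau>0$, put $\theta_c=\tau\xi'_c$. The trial *passes* if every piece $c$ has a diagonal $d'$ with
$$|d'-d|\le\tau,\qquad d'\equiv d\pmod{\lceil\eta\theta_c\rceil},\qquad\tilde f(c,d')\le\theta_c.$$

Write $m_c=m_c(d,\tau)$ and $m=\sum_cm_c$. Passing implies $m_c\le\tau(\xi_c+\eta/B)$ for every $c$. Conversely, rounding a minimizing diagonal toward $d$ gives a permitted $d'$ with $\tilde f(c,d')\le\alpha(m_c+\eta\theta_c)$. So the trial passes whenever $\alpha m_c\le(1-2\eta)\tau\xi_c$ for every $c$. Hence
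$$\exp\Big(-\frac{\alpha m}{(1-2\eta)\tau}\Big)\le\Pr[\text{pass}]\le\exp(\eta-m/\tau).$$
This probability is at most $e^{-1+\eta}$ if $\tau<f(v,d)$. It is at least $e^{-1+4\eta}$ if $\tau\ge\alpha(1+8\eta)f(v,d)$.

For each height use $O(\lambda/\eta^2)$ fresh trials, shared by all entries at that height. *Accept* $\tau$ if at least a fraction $e^{-1+2\eta}$ of them pass.

Set $\tilde f(v,d)=0$ if $\tilde f(c,d)=0$ for all pieces. This happens exactly when $f(v,d)=0$. Otherwise, let $\tilde f(v,d)$ be the least accepted value $(1+\eta)^j\le4b^H$ with $j\ge0$, or $4b^H$ if there is none.

Note that $f\le b^H$. By Hoeffding's inequality and a union bound, with probability $1-1/n$ all entries at this height satisfy $f\le\tilde f\le\alpha(1+10\eta)f$. Since $(1+10\eta)^H\le2$, the induction goes through.

It remains to bound the cost. Piece $c$ has at most $n_c=1+2/(\eta\xi'_c)$ candidate diagonals. Each value of $\xi'_c$ has probability at most $\eta/B$, so $\mathbb E[1/\xi_c']=O(\log(B/\eta))=O(L)$. There are only $\lambda^{O(1)}$ trials. By Markov's inequality, with probability $1-o(1)$ all of them satisfy $\sum_cn_c\le B\lambda^{O(1)}$. We abort otherwise.

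To evaluate a trial, divide the pieces into $O(L)$ groups according to $j=\lceil\log n_c\rceil$. Nested Grover search handles a group of $B_j$ pieces with $\sqrt{B_j2^j}\,\lambda^{O(1)}\le\sqrt B\,\lambda^{O(1)}$ calls. The zero test is one more Grover search.

An entry therefore makes $\sqrt B\,\lambda^{O(1)}$ calls to its pieces. The cost at height $h$ is at most $b^{h/2}\lambda^{O(\lambda/L)}\Lambda=b^{h/2}L^{O(H)}$. ∎

## 4. Estimation and prediction

**Lemma 5.** Let $z_1,\dots,z_b\ge0$ have sum $z$. Each estimator below is a fixed nonnegative function of the data and its coins. Each meets its guarantee except with probability $2^{-L^3}$ over those coins.

(a) There is an estimate in $[(1-\delta)z,z]$ that can be computed with $\sqrt b\,L^{O(1)}$ quantum queries to the $z_i$.

(b) Given $\tau>0$ and known bounds $w_i\ge z_i$ with $\sum_iw_i\le2\tau$, there is an estimate in $[z,z+\delta\tau]$ that reads $L^{O(1)}$ of the $z_i$.

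*Proof.* Let $K=L^{12}$.

(a) If all $z_i$ vanish, return zero. Otherwise, for independent exponentials $\xi_i$, the variable $\min_i\xi_i/z_i$ is exponential with mean $1/z$. It can be computed by minimum finding. The average of $K$ independent copies lies in $(1\pm\delta/4)/z$ except with probability $2e^{-\Omega(\delta^2K)}$. Return $1-\delta/2$ divided by this average.

(b) Let $w=\sum_i w_i$, and return zero if $w=0$. Sample $K$ indices with probabilities $w_i/w$. Return $\delta\tau/2$ plus the sample average of $wz_i/w_i$. By Hoeffding's inequality, that average is within $\delta\tau/4$ of $z$ except with probability $2e^{-\Omega(\delta^2K)}$.

In both cases $\delta^2K=L^4$, and the remaining slack absorbs rounding. ∎

The next lemma combines multiplicative weights [15] with sampling and reweighting of violators, as in Clarkson's algorithm [16].

**Lemma 6.** Fix a finite nonempty set $A$, a number $\sigma>0$, numbers $M_0\ge\dots\ge M_T\ge0$, and functions $\phi_t:A\to[M_t,\infty)$ for $1\le t\le T$. There is a randomized rule that chooses lists $I_t$ of $1/\delta$ elements of $A$, using only data with index less than $t$, with the following property. Put
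$$Y_t=\min\Big(M_{t-1},\min_{\alpha\in I_t}\phi_t(\alpha)\Big),\qquad r_t(\alpha)=\min\big(\sigma,(Y_t-\phi_t(\alpha))_+\big).$$
Then every fixed $\alpha\in A$ satisfies
$$\mathbb E\sum_{t=1}^Tr_t(\alpha)\le\sigma\log|A|+2\delta M_0.$$

*Proof.* At time $t$, give $\alpha$ the weight $\prod_{t'<t}(1+r_{t'}(\alpha)/\sigma)$. Draw the elements of $I_t$ independently from the distribution $\pi_t$ proportional to these weights.

We always have $r_t\le M_{t-1}-M_t$. Moreover, $r_t(\alpha)>0$ only if $\phi_t(\alpha)$ is strictly below every listed value. For one more independent draw from $\pi_t$, this has probability at most $\delta$, by symmetry. So $\mathbb E\langle\pi_t,r_t\rangle\le\delta(M_{t-1}-M_t)$.

The natural logarithm of the final total weight is at most $\ln|A|+\sum_t\langle\pi_t,r_t\rangle/\sigma$. It is at least $(\ln2)\sum_tr_t(\alpha)/\sigma$, because $1+z\ge2^z$ on $[0,1]$. Taking expectations finishes the proof. ∎

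## 5. The refinement

Sections 5–7 prove Proposition 3. Fix an $F$-accurate table $N_0$ of price $C$.

### 5.1 An almost subadditive table

A *scale* is a number $\tau=2^j$ with $j\in\mathbb Z$. It is *available* at $(v,s)$ if
$$\gamma N_0(v,s)\le\tau\le N_0(v,s)/\gamma.$$
There are $O(L)$ available scales.

For $s=(p,q)$, let $\mathcal R(s,\tau)$ be the set of routes whose coordinates lie in $\Gamma(\gamma\tau)$ and within $5\tau$ of $p$. It contains $2^{O(bL)}$ routes, but these involve only $2^{O(L)}$ child states.

At internal nodes, define
$$(\mathcal BX)(v,s)=\min\Big(X(v,s),\ \min_{\tau\text{ available}}\ \min_{a\in\mathcal R(s,\tau)}X[s,a]\Big).$$
At leaves, let $\mathcal BX=X$. Availability always refers to $N_0$. Put
$$N=\frac1J\sum_{j=0}^{J-1}\mathcal B^jN_0.$$
By (2), $D\le\mathcal BN\le N\le N_0$. Both $N$ and $\mathcal BN$ have price $2^{O(LJ)}(C+\Lambda)$.

**Lemma 7.** Let $v$ be internal and let $\tau\ge N_0(v,s)$ be a scale. Every route $a$ with coordinates in $\Gamma(\gamma\tau)$ satisfies
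$$N(v,s)\le N[s,a]+\tau/J.$$

*Proof.* If $\tau$ is unavailable, then $N(v,s)<\gamma\tau\le\tau/J$. If $a\notin\mathcal R(s,\tau)$, then $N[s,a]>5\tau\ge N(v,s)$.

Otherwise $(\mathcal B^{j+1}N_0)(v,s)\le(\mathcal B^jN_0)[s,a]$ for every $j$. Average over $0\le j<J$. The right side averages to $N[s,a]$, and the left side to at least $N(v,s)-N_0(v,s)/J$. ∎

### 5.2 Regular chains

Fix an internal node $v$ and a scale $\tau$. For a chain $d$ on $\Gamma(\gamma\tau)$, write $w_i=N(v_i,(d_{i-1},d_i))$. Call $d$ *$(\kappa,z,g)$-regular* if:

- **(R1)** $|d_0-z|\le\kappa\tau$ and $\sum_iw_i\le2\tau$;
- **(R2)** $\sum_i|d_i-d_{i-1}-gw_i|\le\kappa\tau$;
- **(R3)** $\sum_iw_i\le N[(d_0,d_b),a]+\kappa\tau$ for every route $a$ on $\Gamma(\gamma\tau)$.

Thus $d$ starts near $z$, has slope about $g$ per unit of cost, and is almost shortest for $N$.

**Lemma 8 (rigidity).** If $d$ and $d'$ are both $(\kappa,z,g)$-regular and $|g|\le1-\delta$, then $|d_i-d_i'|\le7\kappa\tau/\delta$ for all $i$.

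*Proof.* Let $E_i=|d_i-d_i'|$. Let $P_i$ and $P_i'$ be the sums of the first $i$ weights of the two chains. By (R1), $E_0\le2\kappa\tau$. By (R2),
$$E_i\le4\kappa\tau+|g|\,|P_i-P_i'|.$$

Apply (R3) for $d$ to the route that follows $d'$ for $i$ children and then follows $d$. Its link cost is $E_0+E_i$, so $P_i-P_i'\le E_i+3\kappa\tau$. By symmetry, $|P_i-P_i'|\le E_i+3\kappa\tau$. Hence $(1-|g|)E_i\le7\kappa\tau$. ∎

Put
$$\kappa_0=\delta^2/b,\qquad\kappa_1=\delta^2/b^2,\qquad G_j=(\kappa_j/4)\mathbb Z\cap[-1,1].$$
Let $\mathrm{sh}_j(z,g)$ be the lexicographically first $(\kappa_j,z,g)$-regular chain, if one exists.

Elements of $G_0$ are called *hints*. An *action* is a pair consisting of a route and a hint for the children. For a state $s=(p,q)$ and a hint $g$, define three action sets, omitting undefined chains:
$$\begin{aligned}
A_0&=\{(\mathrm{sh}_0(z,g'),g'):\ z\in\Gamma(\kappa_0\tau),\ |z-p|\le2\tau,\ g'\in G_0,\ |g'-g|\le\kappa_0\},\\
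A_1&=\{\mathrm{sh}_1(z,g'):\ z\in\Gamma(\kappa_1\tau),\ |z-p|\le2\tau,\ g'\in G_1\}\times G_0,\\
A_2&=\mathcal R(s,\tau)\times G_0.
\end{aligned}$$

A regular chain stays within $2\tau$ of $d_0$. Given (R1), so does any route that violates (R3). Hence $A_0,A_1\subseteq A_2$, and both sets can be computed from the values of $N$ on the child states used by $\mathcal R(s,\tau)$. The sizes satisfy
$$|A_0|=O(b/\delta^2),\qquad\log|A_1|=O(L),\qquad\log|A_2|=O(bL).\tag{3}$$

### 5.3 The passes

We define random tables $U_t(v,s,g)$ for $0\le t\le T$, by induction on height. They will satisfy
$$0\le U_T\le\dots\le U_0\le N.$$
At leaves, $U_t=\min(N,Z)$ for all $t$ and $g$.

The coins for height $h\ge1$ consist of $R=L^2$ independent coin sets for height $h-1$, together with fresh local coins. Let $V_t$ be the average of the $R$ resulting copies of $U_t$ at height $h-1$.

Local coins are independent across passes. Within a pass, the two lists and the two estimators below use independent coins. The same local coins serve all nodes, states, hints, scales and actions.

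At an internal node, set $U_0(v,s,g)=(\mathcal BN)(v,s)$. For an available scale $\tau$ and an action $\alpha=(a,g')\in A_2$, define
$$Q_t(\alpha)=\mathrm{link}(s,a)+\sum_iV_t(v_i,s_i,g'),\qquad M_t=\min_{\alpha\in A_2}Q_t(\alpha).$$
For $t\ge1$, also define
$$\phi_t(\alpha)=Q_t(\alpha)+\delta\big(Q_{t-1}(\alpha)-Q_t(\alpha)\big).$$
We use two estimates of $Q_t$ and two lists.

- **Decrement estimate.** Apply Lemma 5(a) to the numbers $(V_{t-1}-V_t)(v_i,s_i,g')$. Subtract the result from $Q_{t-1}(\alpha)$ and take the positive part. Call this $\widehat Q_t(\alpha)$. On success, $Q_t\le\widehat Q_t\le\phi_t$.
- **Sampled estimate.** For $\alpha\in A_0$, apply Lemma 5(b) to the numbers $V_t(v_i,s_i,g')$, with bounds $N(v_i,s_i)$. This is allowed by (R1). Add the link cost and call the result $\widetilde Q_t(\alpha)$. On success, $Q_t\le\widetilde Q_t\le Q_t+\delta\tau$.
- **Lists.** Apply Lemma 6, with these $M_t$ and $\phi_t$, to $A_1$ with $\sigma_1=32\delta\tau$ and to $A_2$ with $\sigma_2=\sigma_1/b$. This gives lists $I_t^1$ and $I_t^2$. If $A_1$ is empty, so is $I_t^1$.

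For $t\ge1$, let $U_t(v,s,g)$ be the minimum of $U_{t-1}(v,s,g)$ and, over all available scales, the quantities
$$M_{t-1},\qquad\min_{\alpha\in I_t^1\cup I_t^2}\widehat Q_t(\alpha),\qquad\min_{\alpha\in A_0}\widetilde Q_t(\alpha).\tag{4}$$

**Lemma 9.** $U_T$ has price $2^{O(LT)}(C+\Lambda)$.

*Proof.* The index of an entry includes the name of its coin set. To evaluate $U_t(v,s,g)$, first evaluate $N_0(v,s)$ and $U_{t-1}(v,s,g)$. Then evaluate $N$ and all copies of $U_0,\dots,U_{t-1}$ at every child state and hint used by an available scale.

This takes $2^{O(L)}$ calls. It determines the action sets, $Q_0,\dots,Q_{t-1}$, $M_{t-1}$ and both lists at time $t$.

Only the estimates in (4) need children in pass $t$. There are $2/\delta$ listed actions per scale, and each needs $\sqrt b\,L^{O(1)}$ calls. Minimum finding over $A_0$ needs $\sqrt{|A_0|}\,L^{O(1)}=\sqrt b\,L^{O(1)}$ calls. Including copies, scales and error reduction, the total is at most $\beta/2$ if $c_0$ is large enough.

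Let $c(h,t)$ bound the costs of $N_0,N,U_0,\dots,U_t$ at height $h$. Then
$$c(h,t)\le\frac\beta2\,c(h-1,t)+2^{O(L)}\big(c(h,t-1)+c(h-1,t-1)\big)+\Lambda.$$
For some $C'=2^{O(LJ)}(C+\Lambda)$, we have $c(h,0)\le C'\beta^h$ and $c(0,t)\le C'$. Induction gives $c(h,t)\le C'2^{c_1Lt}\beta^h$ for a large constant $c_1$. Finally, $J\le T$. ∎

## 6. The refined value is rarely too small

**Lemma 10.** For each fixed entry,
$$\Pr\big[U_T(v,s,g)<(1-1/L)D(v,s)\big]=o(1).$$

*Proof.* Define the *deficit* of an entry as $\zeta=(1-U_T/D)_+\in[0,1]$, with $\zeta=0$ when $D=0$.

The child entries occurring in the action sets of an entry form a deterministic set. Choose an even integer $\nu=\Theta(L)$ such that this set always has size at most $2^\nu$. We prove by induction that, at height $h$,
$$\|(\zeta-h\gamma)_+\|_\nu\le\gamma,\tag{5}$$
where $\|W\|_\nu=(\mathbb E|W|^\nu)^{1/\nu}$. At leaves, $\zeta=0$.

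At an internal node, condition on the child tables and the list coins. Over all passes, the entry uses $2^{O(L)}$ estimates. Let $\mathcal F$ be the event that one of them fails. Then $\Pr[\mathcal F]\le2^{O(L)-L^3}$.

Outside $\mathcal F$, every quantity in (4) is at least $Q_T(\alpha)$ for some action $\alpha$. Also $U_0\ge D$. For a child entry $e$, let $\bar\zeta_e$ be its average deficit over the $R$ copies, so that $V_T\ge(1-\bar\zeta_e)D$ at $e$. By (2),
$$\zeta\le\max_e\bar\zeta_e+\mathbf 1_{\mathcal F}.$$

Fix $e$, and let $W_1,\dots,W_R$ be the independent copies of $(\zeta_e-(h-1)\gamma)_+$. By induction, $\mathbb EW_j\le\|W_j\|_\nu\le\gamma$. Therefore
$$(\bar\zeta_e-h\gamma)_+\le\Big|\frac1R\sum_j(W_j-\mathbb EW_j)\Big|.$$
For independent centered variables, symmetrization and Khintchine's inequality give
$$\Big\|\sum_jX_j\Big\|_\nu\le2\sqrt\nu\,\Big(\sum_j\|X_j\|_\nu^2\Big)^{1/2}.$$
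Thus $\|(\bar\zeta_e-h\gamma)_+\|_\nu=O(\gamma\sqrt{\nu/R})=o(\gamma)$.

Taking a maximum over at most $2^\nu$ entries increases this bound by a factor of at most two. Also $\|\mathbf 1_{\mathcal F}\|_\nu=2^{-\Omega(L^2)}=o(\gamma)$. This proves (5).

By Markov's inequality, $\Pr[\zeta>(H+2)\gamma]\le2^{-\nu}$. Finally, $(H+2)\gamma<1/L$. ∎

## 7. The refined value is not much too large

**Lemma 11.** For every node $u$ and state $s_u$, with $k=D(u,s_u)$,
$$\mathbb E\,\big(U_T(u,s_u,0)-k\big)_+=O(Fk/L).$$

This is immediate if $k=0$ or $u$ is a leaf, so assume neither holds. The objects in Sections 7.1 and 7.2 are deterministic and are used only in the analysis.

### 7.1 The comparison tree

We assign a state $s_v=(p_v,q_v)$ and a scale $\tau_v$ to each node $v$ in the subtree of $u$, from the top down. Write $k_v=D(v,s_v)$, and let $v^-$ be the parent of $v$. Let $\tau_v$ be the least scale with
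$$\tau_v\ge Fk_v+\tau_{v^-}/(8b),$$
omitting the second term at $u$.

For internal $v$, take a chain attaining equality in (2) and round it to $\Gamma(\gamma\tau_v)$. Call the result $d^v$, and give $v_i$ the state $(d^v_{i-1},d^v_i)$. By (1),
$$\mathrm{link}(s_v,d^v)\le2\gamma\tau_v,\qquad\sum_ik_{v_i}\le k_v+2b\gamma\tau_v.\tag{6}$$
Since $\gamma F\le2^{-2L}$, it follows that
$$F\sum_ik_{v_i}\le2\tau_v,\qquad\sum_i\tau_{v_i}\le5\tau_v.\tag{7}$$

Put $S=8Fk$. Let $k^{(j)}$ and $\tau^{(j)}$ be the sums of $k_v$ and $\tau_v$ at depth $j$ below $u$. Then
$$k^{(j+1)}\le k^{(j)}+2b\gamma\tau^{(j)},\qquad\tau^{(j+1)}\le2Fk^{(j+1)}+\tau^{(j)}/4.$$
Induction gives $k^{(j)}\le k+2jb\gamma S\le2k$ and
$$\tau^{(j)}\le S.\tag{8}$$

Define
$$w_v=N(v,s_v),\qquad\Delta_v=q_v-p_v,\qquad\rho_v=\Delta_v/w_v,$$
with $0/0=0$. Thus $|\Delta_v|\le k_v\le w_v\le\tau_v$. For internal $v$, also define
$$w_v'=\sum_iw_{v_i},\qquad\Delta_v'=\sum_i\Delta_{v_i},\qquad g_v=\Delta_v'/w_v',$$
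$$e_v=|w_v'-w_v|,\qquad\mathrm{Var}_v=\sum_iw_{v_i}(\rho_{v_i}-g_v)^2.$$
At leaves put $e_v=0$. By (6) and (7), $|\Delta'_v-\Delta_v|\le2\gamma\tau_v$ and $w_v'\le2\tau_v$.

**Claim A.** $\sum_v(e_v+\mathrm{Var}_v)=O(HS/J)$, where the sum is over internal nodes.

*Proof.* Lemma 7 applied to $d^v$ gives $w_v\le w_v'+2\tau_v/J$. So $e_v\le w_v'-w_v+4\tau_v/J$. The differences $w_v'-w_v$ telescope to at most $S$, by (8). Hence $\sum_v e_v\le S+4HS/J=O(HS/J)$.

Let $\psi(\Delta,w)=\Delta^2/w$ on the convex cone $|\Delta|\le w$. There $0\le\psi\le w$, and the two partial derivatives have absolute value at most $2$ and $1$. Therefore
$$\begin{aligned}
\mathrm{Var}_v&=\sum_i\psi(\Delta_{v_i},w_{v_i})-\psi(\Delta_v',w_v')\\
&\le\sum_i\psi(\Delta_{v_i},w_{v_i})-\psi(\Delta_v,w_v)+4\gamma\tau_v+e_v.
\end{aligned}$$
The $\psi$ terms telescope to at most $S$, and the claim follows. ∎

Call an internal node *smooth* if $e_v+\mathrm{Var}_v\le b^{-6}\tau_v$. Classify each internal node $v$ as follows.

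- It is *bad* if $v=u$, or if $v$ or its parent is not smooth.
- It is *settled* if it is not bad and $w_v'-|\Delta_v'|\le2\delta\tau_v$.
- It is *active* otherwise.

Claim A, (7) and $J=b^7$ give
$$\sum_{v\text{ bad}}\tau_v=O(HS/b).\tag{9}$$

### 7.2 Distinguished actions

For $j=0,1$, let $g_v^j$ be $g_v$ rounded toward zero to $G_j$. Let $z_v^j$ be $d_0^v$ rounded to $\Gamma(\kappa_j\tau_v)$. The hint that we follow at $v$ is $\hat g_v=g^0_{v^-}$, with $\hat g_u=0$.

**Claim B.** Let $v$ be active. For $j=0,1$, we have $|g_v^j|\le1-\delta$, and $d^v$ is $(\kappa_j,z_v^j,g_v^j)$-regular at scale $\tau_v$. Moreover, $|g_v^0-\hat g_v|\le\kappa_0$.

*Proof.* Write $\tau=\tau_v$. Activity and $w_v'\le2\tau$ give $|g_v|\le1-\delta$ and $w_v'>2\delta\tau$. Condition (R1) is immediate.

For (R2), Cauchy–Schwarz gives
$$\sum_i|\Delta_{v_i}-g_v^jw_{v_i}|\le\sqrt{w_v'\mathrm{Var}_v}+\kappa_jw_v'/4\le(\sqrt2\,b^{-3}+\kappa_j/2)\tau\le\kappa_j\tau.$$
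For (R3), Lemma 7 shows that every route $a$ on $\Gamma(\gamma\tau)$ satisfies
$$N[(d^v_0,d^v_b),a]\ge w_v-\tau/J-2\gamma\tau\ge w_v'-(b^{-6}+2/J)\tau\ge w_v'-\kappa_j\tau.$$

It remains to compare the hints. Smoothness of $v$ gives $w_v\ge\delta\tau$. Smoothness of its parent gives
$$w_v(\rho_v-g_{v^-})^2\le b^{-6}\tau_{v^-}\le8b^{-5}\tau.$$
So $|\rho_v-g_{v^-}|=o(\kappa_0)$. Also
$$|g_v-\rho_v|\le\frac{|\Delta_v'-\Delta_v|+e_v}{w_v'}\le\frac{2\gamma+b^{-6}}{2\delta}=o(\kappa_0).$$
The two roundings add at most $\kappa_0/2$. ∎

At every internal node, distinguish the action $\alpha^2=(d^v,g_v^0)$. At an active node, also distinguish
$$\alpha^j=\big(\mathrm{sh}_j(z_v^j,g_v^j),\,g_v^0\big)\qquad(j=0,1),$$
at scale $\tau_v$. These exist by Claim B. By Lemma 8, their coordinates differ from those of $d^v$ by at most $7\kappa_j\tau_v/\delta$.

Let $\mathcal S_v$ be the set of states assigned to $v$ by its parent's distinguished actions, and let $\mathcal S_u=\{s_u\}$. Then $|\mathcal S_v|\le3$. Since $14\delta\tau_{v^-}/b\le\tau_{v^-}/(8b)$, every $s\in\mathcal S_v$ satisfies
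$$\|s-s_v\|\le\tau_v.$$

In particular, $N_0(v,s)\le2F\tau_v\le\tau_v/\gamma$. So for internal $v$ and $s\in\mathcal S_v$, one of the following holds.

- **(i)** The scale $\tau_v$ is unavailable at $(v,s)$, and $U_t(v,s,\hat g_v)\le N_0(v,s)<\gamma\tau_v$ for all $t$.
- **(ii)** The scale $\tau_v$ is available. Each distinguished $\alpha^j$ then belongs to the set $A_j$ for the entry $(v,s,\hat g_v)$ at this scale.

To check (ii), write $s=(p,q)$. The chain $d^v$ lies within $3\tau_v$ of $p$, and $|z_v^j-p|\le2\tau_v$. The hint condition for $A_0$ is the last part of Claim B.

### 7.3 Cumulative excess

Define
$$X_t(v)=\max_{s\in\mathcal S_v}\big(U_t(v,s,\hat g_v)-k_v-\|s-s_v\|\big)_+,\qquad\Phi(v)=\mathbb E\sum_{t=1}^TX_t(v).$$
The sequence $X_t(v)$ is nonincreasing in $t$. At a leaf, $Z\le(1+\gamma)D$ and (1) give $X_t(v)\le2\gamma\tau_v$.

At every node,
$$X_0(v)\le w_v-k_v+e_v+2\gamma\tau_v.\tag{10}$$
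This is clear at leaves and for states in case (i). In case (ii), it follows from
$$U_0(v,s,\hat g_v)\le N[s,d^v]\le\|s-s_v\|+2\gamma\tau_v+w_v'.$$

Fix an internal node $v$ and a state $s\in\mathcal S_v$. Write $\tau=\tau_v$ and $U_t=U_t(v,s,\hat g_v)$. Let $C_t$ be the average of $\sum_iX_t(v_i)$ over the $R$ copies. It is nonnegative and nonincreasing, and
$$\mathbb E\sum_{t=1}^TC_t=\sum_i\Phi(v_i).$$
Put
$$B_t=k_v+\|s-s_v\|+4b\gamma\tau+C_t,\qquad\mathrm{loss}(v,s)=\mathbb E\sum_{t=1}^T(U_t-B_t)_+.$$
The definitions give
$$\Phi(v)\le\sum_i\Phi(v_i)+4Tb\gamma\tau_v+\sum_{s\in\mathcal S_v}\mathrm{loss}(v,s).\tag{11}$$

In case (i) the loss is zero, so assume case (ii). All distinguished actions send the hint $g_v^0=\hat g_{v_i}$ and use states in $\mathcal S_{v_i}$. By (6) and the definition of $X_t(v_i)$,
$$Q_t(\alpha^2)\le B_t.\tag{12}$$
For $\alpha^j$ with $j=0,1$, the same calculation has $2b+2$ extra endpoint displacements. Each is at most $7\kappa_j\tau/\delta$. So at an active node,
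$$Q_t(\alpha^0)\le B_t+28\delta\tau,\qquad Q_t(\alpha^1)\le B_t+28\delta\tau/b\le B_t+\sigma_2.\tag{13}$$

**Bad and settled nodes.** By (4) and (12), $U_t\le M_{t-1}\le B_{t-1}$. Hence
$$\sum_t(U_t-B_t)_+\le\sum_t(C_{t-1}-C_t)\le C_0.$$
Apply (10) to the children, and use (7) and $\sum_ik_{v_i}\ge|\Delta_v'|$. This gives
$$\mathrm{loss}(v,s)\le(w_v'-|\Delta_v'|)+\sum_ie_{v_i}+10\gamma\tau.\tag{14}$$
The first term is at most $2\tau$ at a bad node and at most $2\delta\tau$ at a settled node.

**Active nodes.** Condition on all child tables. This fixes $B_t$, $M_t$ and $\phi_t$, and leaves the distribution of the local coins unchanged. Let $Y_t^j$ and $r_t^j$ be the quantities of Lemma 6 for $A_j$, where $j=1,2$.

Each distinguished action has link cost at most $2\tau$ and total $N$-weight at most $2\tau$. So $Q_0(\alpha^j)\le4\tau$, and $U_t\le M_0\le4\tau$ for $t\ge1$.

Put $\theta_t^j=\phi_t(\alpha^j)-Q_t(\alpha^j)\ge0$. These terms telescope:
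$$\sum_t\theta_t^j\le\delta\,Q_0(\alpha^j)\le4\delta\tau.$$

Suppose that in pass $t$ the estimates for $\alpha^0$ and for all listed actions succeed. By (4) and (13),
$$U_t\le\min(B_t+\sigma_1,\ Y_t^1,\ Y_t^2).$$
Split $(U_t-B_t)_+$ into its part below $\sigma_2$ and its part above $\sigma_2$. Using (12) and (13),
$$\begin{aligned}
(U_t-B_t)_+&\le\min\big(\sigma_2,(Y_t^2-B_t)_+\big)+\min\big(\sigma_1,(Y_t^1-B_t-\sigma_2)_+\big)\\
&\le r_t^2(\alpha^2)+\theta_t^2+r_t^1(\alpha^1)+\theta_t^1.
\end{aligned}$$

Failed estimates contribute at most $4\tau T(2/\delta+1)2^{-L^3}\le\delta\tau$ in expectation. Lemma 6 and (3) now give
$$\mathrm{loss}(v,s)\le\sigma_1\log|A_1|+\sigma_2\log|A_2|+O(\delta\tau)=O(\delta L\tau)=O(\tau/L^3).\tag{15}$$

**Summing over the tree.** Iterate (11) down to the leaves. By (8), (9), (14), (15) and Claim A,
$$\Phi(u)=O\Big(HS\big(Tb\gamma+1/b+1/J+\delta+L^{-3}\big)\Big)=O(HS/L^3).$$
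Since $X_t(u)=(U_t(u,s_u,0)-k)_+$ is nonincreasing and $T\ge H/L^2$,
$$\mathbb EX_T(u)\le\Phi(u)/T=O(S/L)=O(Fk/L).$$
This proves Lemma 11. ∎

### 7.4 Proof of Proposition 3

By Lemmas 10 and 11 and Markov's inequality, each fixed entry satisfies
$$(1-1/L)\,D(v,s)\le U_T(v,s,0)\le\big(1+O(F/L)\big)D(v,s)$$
with probability at least $3/4$.

Take the median over $O(\lambda)$ independent coin sets and multiply it by $1+2/L$. There are $n^{O(1)}$ pairs $(v,s)$. By a Chernoff bound and a union bound, the resulting table is $(1+O(F/L))$-accurate with probability at least $1-1/n$. By Lemma 9, its price is $2^{O(LT)}(C+\Lambda)$.

This proves Proposition 3 and completes the proof of Theorem 1. ∎
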